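\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{Lem}[theo]{Lemma}
\newtheorem{Prop}[theo]{Proposition}
\newtheorem{Cor}[theo]{Corollary}
\newcommand{\Gr}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\title{\Large Dimension drop of the harmonic measure for all finitely supported random walks on real and complex Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent \textbf{Abstract:}
We consider a finitely supported random walk generating a non-elementary discrete group of isometries of a real or complex hyperbolic space of any dimension. We prove that the dimension $h/l$ of its harmonic measure is always strictly smaller than the critical exponent of the group. The harmonic measure is therefore singular with respect to the Lebesgue and Patterson--Sullivan measures, which proves the singularity conjecture of Kaimanovich and Le Prince for these spaces. The proof rests on an inequality for the minors of the Green function. Partial results are obtained for the other rank one symmetric spaces.

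\vspace{0.5cm}

\noindent \textbf{Keywords:} random walk, harmonic measure, entropy, dimension drop, Kleinian group, singularity conjecture.

\noindent \textbf{MSC:} 60G50, 60J50, 22E40, 20F67, 28A78.

\section*{Introduction}

Let $X$ be a rank one symmetric space of non-compact type, and let $\mu$ be a probability measure with finite support generating a non-elementary discrete group $G$ of isometries of $X$. The random walk $x_n=h_1\cdots h_n$ with independent $\mu$-distributed increments converges to the boundary $\partial X$, and the law $\nu$ of its limit is the harmonic measure. The asymptotic entropy $h$, the rate of escape $l$ and the critical exponent $v$ of $G$ satisfy
\begin{equation}\label{fund}
\dim\nu=\frac hl\leq v\ .
\end{equation}
The bound $\dim \nu\le h/l$ is due to Le Prince \cite{LP}, and the equality to Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM} and, in this generality, to Tanaka \cite{T}.

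The main theorem of \cite{LP}, which holds in Gromov hyperbolic spaces, provides \emph{some} measures $\mu$ for which $\dim\nu$ is small, and for which $\nu$ is consequently singular with respect to the natural measure on the boundary. The same paper asks whether $\nu$ can have the maximal dimension $v$. We show that in real and complex hyperbolic spaces the dimension drops, and $\nu$ is singular, for \emph{every} finitely supported $\mu$.

Singularity with respect to the Lebesgue measure is the conjecture of Kaimanovich and Le Prince \cite{KLP}, in its now usual form for discrete groups. In rank one it is known for non-uniform lattices (\cite{GLJ}, \cite{GT}) and for groups of infinite covolume \cite{KZ2}. For cocompact Fuchsian groups it was recently proved by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bo} then treated the cocompact lattices of $\mathbb H^n_\R$ which contain a convex cocompact codimension one subgroup, when the support of $\mu$ generates the lattice as a semigroup. Such a subgroup always exists for $n=3$, but its existence is an open problem in higher dimensions. None of these results applies to cocompact lattices of $\mathbb H^n_\C$, $n\geq 2$. For groups of infinite covolume, the finer comparison of $\nu$ with the Patterson--Sullivan measure has been carried out for large classes of groups which are not convex cocompact (\cite{GT}, \cite{KZ1}) and for some walks on Fuchsian Schottky groups \cite{GL}.

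\vspace{5pt}

Our result is the following; it is stated in a more complete form in Section \ref{main}.

\vspace{5pt}

\noindent\textbf{Theorem \ref{thm} and Corollary \ref{cor}.}
{\em Let $X=\mathbb H^n_\R$ or $\mathbb H^n_\C$, $n\geq 2$. Let $\mu$ be a probability measure whose support is finite and generates, as a group, a non-elementary discrete group $G$ of isometries of $X$. Then
$$h<lv\ .$$
Hence $\dim\nu<v$, and $\nu$ is singular with respect to every conformal measure of $G$, in particular with respect to the Lebesgue measure on $\partial X$.}

\vspace{5pt}

\noindent The measure need not be symmetric and the group need not be geometrically finite. One cannot replace the finite support by an exponential moment (see the appendix of \cite{LNP}). Nor is there a gap uniform in $\mu$, since for convex cocompact groups $h/l$ can be arbitrarily close to $v$ \cite{GMM}.

\vspace{5pt}

The paper is organized as follows. In Section \ref{equality} we show that if $h=lv$, then the measure on pairs of boundary points defined by the bilateral trajectories has an explicit density $K(\xi,\eta)$, equal to $|\xi-\eta|^{-2v}$ in the real case. The idea of seeking a contradiction in this identity, by factorizing $K$ through an operator on $\ell^2$, is that of \cite{KT}. There and in \cite{Bo}, the contradiction comes from a dimension count relative to a subgroup whose limit set separates the boundary. We use no such subgroup. Instead we prove in Section \ref{determinants} an upper bound for all the determinants $\det K(\xi_i,\eta_j)$, which depends on an arbitrary weight function. In Section \ref{small} we take a weight varying along a closed geodesic, and the Taylor expansion of $K$ violates the bound as soon as $v<\dim X$. This settles the real case. In the complex case the value $v=\dim X$, which is that of lattices, is exactly critical for this argument. We treat it in Section \ref{critical}, where adding the contributions of many scales gains a logarithm.

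\vspace{5pt}

In the quaternionic and octonionic spaces our result is incomplete. For Zariski dense groups we obtain $h<lv$ except for cocompact lattices and for convex cocompact groups with $v=\dim X$. In particular we do not settle the singularity conjecture for cocompact lattices in $\mathrm{Sp}(n,1)$, $n\geq 2$, and $\mathrm F_4^{-20}$; these are the only cases left in rank one. We do not consider groups of higher rank.

\section{Preliminaries and notations}\label{prelim}

The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Rank one symmetric spaces}

We normalize the metric $d$ of $X$ so that the maximum of the sectional curvature is $-1$. We fix $o\in X$, write $(\cdot|\cdot)$ for the Gromov product at $o$, and compute dimensions on $\partial X$ with the distance $e^{-(\xi|\eta)}$.

We use the half-space model (see \cite{CDKR}). There are Euclidean spaces $V$ and $Z$ such that $N=V\times Z$ is a group for the law
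$$(z,t)(z',t')=(z+z',\,t+t'+2[z,z'])\ ,$$
where $[z,z']\cdot t=J_tz\cdot z'$ and the skew-symmetric maps $J_t$ satisfy $J_t^2=-|t|^2$. In the real case $Z=0$. For $\mathbb H^n_\C$ we have $V=\C^{n-1}$, $Z=\R$ and $[z,z']=\operatorname{Im}\sum z_i\bar z_i'$. We put
$$Q=\dim V+2\dim Z\ ,\qquad \delta_r(z,t)=(rz,r^2t)\ ,\qquad \|(z,t)\|=(|z|^4+|t|^2)^{1/4}\ .$$
Then $X=N\times(0,\infty)$ and $\partial X=N\cup\{\infty\}$. The last coordinate of $x\in X$ is denoted by $y(x)$. Left translations and the maps $(\xi,y)\mapsto(\delta_r\xi,ry)$ are isometries. The coordinates can be chosen so that a given geodesic joins $0$ to $\infty$ and a given point on it is $(0,1)$. An isometry fixing $0$ and $\infty$ has the form $(\xi,y)\mapsto(\delta_r\kappa\xi,ry)$, where $\kappa$ is an automorphism of $N$ acting orthogonally on $V$ and $Z$. The volume is proportional to $y^{-Q-1}d\xi\,dy$ and the Laplacian is
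\begin{equation}\label{lap}
(y\partial_y)^2-Qy\partial_y+y^2\mathcal L_1+y^4\mathcal L_2\ ,
\end{equation}
with $\mathcal L_1$, $\mathcal L_2$ left-invariant differential operators on $N$.

For $x=(\zeta,y)\in X$ and $\xi\in N$, with $\xi^{-1}\zeta=(z,t)$, the Poisson kernel is
$$p(x,\xi)=\frac{y}{\big((y^2+|z|^2)^2+|t|^2\big)^{1/2}}\ .$$
The function $-\log p(\cdot,\xi)$ is a Busemann function at $\xi$, the function $p(\cdot,\xi)^s$ is an eigenfunction of the Laplacian with eigenvalue $s(s-Q)$, and
\begin{equation}\label{gromov}
e^{-2(\xi|\eta)}=\|\xi^{-1}\eta\|^2\,p(o,\xi)\,p(o,\eta)\ .
\end{equation}
The formula $\varrho\big((\xi,y),(\xi',y')\big)=\|\xi^{-1}\xi'\|+|y-y'|$ defines a distance on $N\times[0,\infty)$ \cite{Cy}. By homogeneity,
\begin{equation}\label{steps}
p(x,\xi)\asymp \frac{y(x)}{\varrho(x,\xi)^2}\ ,\qquad\text{and}\qquad d(x,x')\leq r\ \Longrightarrow\ \varrho(x,x')\leq C_r\,y(x)\ .
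\end{equation}

\subsection{Discrete groups}\label{groups}

Let $G$ be a non-elementary group acting properly discontinuously by isometries on $X$; we allow the action to have a finite kernel. We write $|g|=d(o,go)$. The limit set $\Lambda$ is perfect, and the critical exponent $v$ of the series $\sum e^{-s|g|}$ satisfies $0<v\leq Q$. Since a unit ball contains $go$ for a bounded number of $g$, we have for $E\subset X$, with unit neighbourhood $E'$,
\begin{equation}\label{volume}
\sum_{g\,:\,go\in E}y(go)^s\leq C_s\int_{E'}y^{s-Q-1}\,d\xi\,dy\ .
\end{equation}

\subsubsection*{Conformal measures}
A non-zero finite measure $\sigma_o$ on $\partial X$ is conformal of dimension $s$ if
$$\frac{d\,g\sigma_o}{d\sigma_o}(\xi)=\lim_{x\to\xi}e^{s(d(o,x)-d(go,x))}\qquad(g\in G)\ .$$
The Lebesgue (visual) measure is conformal of dimension $Q$. We shall use the following results of Patterson--Sullivan theory (\cite{Su}, \cite[Chapter 1]{Ro}).

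\begin{Prop}\label{PS}
We have $\#\{g:|g|\leq r\}\leq Ce^{vr}$, and every conformal measure has dimension at least $v$. If $\sum e^{-v|g|}=\infty$, there is a unique conformal probability measure $\sigma_o$ of dimension $v$. It has no atom, its support is $\Lambda$, and $G$ acts ergodically on $(\partial X\times\partial X,\sigma_o\otimes\sigma_o)$.
\end{Prop}

\noindent In the divergent case we put, on $N$,
$$\sigma=p(o,\cdot)^{-v}\sigma_o\ ,\qquad K(\xi,\eta)=\|\xi^{-1}\eta\|^{-2v}\ .$$
Then $g\sigma_o=p(go,\cdot)^v\sigma$. By (\ref{gromov}), $K\,\sigma\otimes\sigma=e^{2v(\cdot|\cdot)}\sigma_o\otimes\sigma_o$. This measure is $G$-invariant and does not depend on the coordinates.

\subsubsection*{The minimal subspace}
As $G$ fixes no point of $\partial X$, its Zariski closure $\mathbf G$ is reductive. By the Karpelevich--Mostow theorem, $\mathbf G$ preserves a totally geodesic subspace $Y$, of dimension at least $2$, and acts transitively on $\partial Y$. We call $Y$ the minimal subspace of $G$. It is a rank one symmetric space, and it is real or complex hyperbolic if $X$ is. Replacing $X$ by $Y$ and normalizing the metric changes neither $h$ nor $lv$. \emph{Until Section \ref{main} we assume that $Y=X$.}

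\begin{Lem}\label{zariski}
Suppose that $0$ and $\infty$ are the fixed points of a hyperbolic element $\gamma\in G$. A polynomial on $N$ which vanishes on $\Lambda\cap\{\|\xi\|<1\}$, or on $\Lambda\cap\{1<\|\xi\|<\infty\}$, is zero.
\end{Lem}
\begin{proof}
Regard $\partial X$ as a real projective variety, with affine chart $N$. The Zariski closure of either set is mapped into itself by $\gamma$ or by $\gamma^{-1}$, so it is $\gamma$-invariant by the descending chain condition. It therefore contains $\Lambda\setminus\{0,\infty\}$, and equals the Zariski closure of $\Lambda$. The latter is $\mathbf G$-invariant, hence equal to $\partial X$.
\end{proof}

\subsection{Random walk}

Let $\mu$ be a probability measure whose support is finite and generates the group $G$, and let $R=\max\{|s|:\mu(s)>0\}$. Recall that $l=\lim \E|x_n|/n$ and $h=\lim -\E\log\mu^n(x_n)/n$, and that both limits also hold almost surely without the expectation. The reflected measure $\check\mu(g)=\mu(g^{-1})$ has the same $h$ and $l$. Its harmonic measure is denoted by $\check\nu$.

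By \cite{K00}, $l>0$, the sequence $x_no$ converges to a point $x_\infty\in\partial X$, and its distance to the ray $[o,x_\infty)$ is $o(n)$. The measure $\nu$ is the only $\mu$-stationary probability measure on $\partial X$, it has no atom, and $(\partial X,\nu)$ is the Poisson boundary. Therefore \cite{KV}
\begin{equation}\label{entropy}
\E\log\frac{d\,x_n\nu}{d\nu}(x_\infty)=nh\ .
\end{equation}
The integral formula for the rate of escape (\cite[Section 3]{LP}, where it is exact for CAT$(-1)$ spaces), applied to $\mu^n$, reads
$$nl=\E|x_n|-2\,\E\int(x_n^{-1}o|\eta)\,d\nu(\eta)\ .$$
Moreover $\sup_{\xi\in\partial X}\int(\xi|\eta)\,d\nu(\eta)<\infty$ \cite{BQ}. Since $(x|\eta)\le(\xi|\eta)$ for $x\in[o,\xi)$, we get
\begin{equation}\label{drift}
\E|x_n|\leq nl+C\ .
\end{equation}

Averaging $\mu$ with the Dirac mass at the identity $e$ halves $h$ and $l$ and does not change $\nu$. So we assume that $\mu(e)>0$. Let $Pf(g)=\sum_s\mu(s)f(gs)$ be the Markov operator on $\ell^2(G)$. As $G$ is non-amenable, Kesten's criterion applied to $P^*P$ gives $\|P\|<1$. The Green operator $\Gr=(1-P)^{-1}$ is thus bounded, with matrix $\Gr(g,g')=\sum_{n\geq0}\mu^n(g^{-1}g')$.

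\section{The case of equality in the fundamental inequality}\label{equality}

For hyperbolic groups and geometrically finite groups, results of the following type are found in \cite{BHM}, \cite{GMM} and \cite{GT}. The proof given here does not use the Ancona inequalities, and so applies to any discrete group.

\begin{Prop}\label{ac}
If $h=lv$, then $\sum e^{-v|g|}=\infty$, and $\nu$ and $\check\nu$ are absolutely continuous with respect to $\sigma_o$.
\end{Prop}
\begin{proof}
The walk visits $g$ with probability $\Gr(e,g)/\Gr(e,e)$, so the Markov property gives $\Gr(e,g)\,g\nu\leq\Gr(e,e)\,\nu$. With (\ref{entropy}) this yields $\E\log\Gr(e,x_n)\leq C-nh$. Put $\Phi(g)=\log\Gr(e,g)+v|g|$. By (\ref{drift}) and $h=lv$, we have $\E\,\Phi(x_n)\leq C$ for all $n$.

For an integer $T\geq1$ consider the measures on $G$
$$m_T=\frac1T\sum_{n=1}^T\mu^n\ ,\qquad \pi_T(g)=\frac1T\,e^{-v|g|}\,\mathbf 1_{|g|\leq RT}\ .$$
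We have $m_T\leq e^{\Phi}\pi_T$, and the mass of $\pi_T$ is bounded by Proposition \ref{PS}. Hence $m_T\{\Phi\leq-s\}\leq Ce^{-s}$. The negative part of $\Phi$, and then its positive part, have bounded $m_T$-integrals. So there is a constant $A$ such that the restriction $m'_T$ of $m_T$ to $\{\Phi\leq A\}$ has mass at least $1/2$ for all $T$. As $m_T'\leq e^A\pi_T$, the series $\sum e^{-v|g|}$ diverges.

Push these measures to $X\cup\partial X$ by $g\mapsto go$, and let $T\to\infty$ along a subsequence on which they converge weakly. The limit of $m_T$ is $\nu$. The limit of $\pi_T$ is carried by $\partial X$. It is conformal of dimension $v$, because for fixed $g$ we have $\pi_T(g^{-1}g')=e^{v(|g'|-d(go,g'o))}\pi_T(g')$ outside a set of $g'$ to which both sides give mass $O(1/T)$. It is thus a multiple of $\sigma_o$. The limit of $m'_T$ is non-zero and is dominated by $\nu$ and by $C\sigma_o$. So the absolutely continuous part of $\nu$ is non-zero. This part is stationary, hence equal to $\nu$. The same proof applies to $\check\nu$.
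\end{proof}

We now introduce the harmonic current (compare \cite{K94}). Let $(x_n)_{n\in\Z}$ be the bilateral walk with $x_0=e$. Its past $(x_{-n})_{n\geq0}$ is a $\check\mu$-walk independent of its future, and $x_{-\infty}\neq x_\infty$ almost surely. Let $\mathbf P$ be the sum over $g\in G$ of the laws of $(gx_n)_{n\in\Z}$. This measure on $G^\Z$ is invariant under $G$ and under the shift.

A \emph{clock} on a shift-invariant set $E$ of paths is a measurable map $T:E\to\Z$ which decreases by $1$ under the shift. An example is the first time at which the path is closest to $o$. The number
$$\mathbf Q(E)=\mathbf P(E\cap\{T=0\})$$
does not depend on the clock: given another clock $T'$, split $E$ according to the value of $T-T'$ and use shift invariance. So $\mathbf Q$ is a $G$-invariant measure on the shift-invariant sets. Let $\Theta$ be its image under the pair of endpoints $(x_{-\infty},x_\infty)$.

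\begin{Prop}\label{current}
If $h=lv$, then $\Theta=c\,K\,\sigma\otimes\sigma$ with $0<c<\infty$, and for all $g\in G$
\begin{equation}\label{density}
g\nu\leq C\,p(go,\cdot)^v\sigma\ ,\qquad g\check\nu\leq C\,p(go,\cdot)^v\sigma\ .
\end{equation}
\end{Prop}
\begin{proof}
Let $E$ be the set of paths whose geodesic $(x_{-\infty},x_\infty)$ passes within distance $r$ of $o$. Take as a clock the first time at which the projection of the path on this geodesic is beyond the projection of $o$. If $x_0=e$ and $(gx_n)$ belongs to $E\cap\{T=0\}$, then $g^{-1}o$ is within distance $r$ of the segment joining the projections of $x_{-1}o$ and $o$ on $(x_{-\infty},x_\infty)$. This segment has length at most $R$, so the number of such $g$ is bounded, and $\mathbf Q(E)<\infty$. Thus $\Theta$ is locally finite off the diagonal. It is non-zero, invariant, and dominated by $\sum_g g\check\nu\otimes g\nu$, which is absolutely continuous with respect to $\sigma_o\otimes\sigma_o$. The first assertion follows by ergodicity.

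On the paths which visit $e$, take the first visit as a clock. We obtain $\nu'\otimes\nu\leq\Theta$, where $\nu'\le\check\nu$ is the law of $x_{-\infty}$ restricted to the event that the past never returns to $e$. By transience $\nu'\neq0$, and $\nu'$ has no atom. Choose two disjoint compact sets of positive $\nu'$-measure. Every $\eta$ is at a definite distance from one of them, so the inequality $\nu'\otimes\nu\leq ce^{2v(\cdot|\cdot)}\sigma_o\otimes\sigma_o$ gives $\nu\leq C\sigma_o$. The last visit to $e$ gives in the same way $\check\nu\leq C\sigma_o$. It remains to translate by $g$.
\end{proof}

\section{An inequality for determinants}\label{determinants}

\subsection{Minors of the Green function}

Fix $c_0>0$ with $e^{c_0}\|P\|<1$. For a bounded function $u:X\to\R$, which we also regard as the function $g\mapsto u(go)$ on $G$, put
$$\omega(g)=\max_{\mu(s)>0}|u(gs)-u(g)|\ ,\qquad F=\{g:\omega(g)>c_0\}\ ,\qquad S(u)=\sum_{g\in F}\omega(g)\ .$$
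We call $u$ a \emph{weight} if $F$ is finite. The point of the next lemma is that $S(u)$ is paid only once, whatever the size of the determinant.

\begin{Lem}\label{green}
There is a constant $C$ such that for every weight $u$, every $k$ and all $a_1,\dots,a_k,b_1,\dots,b_k\in\ell^2(G)$,
$$\big|\det\langle a_i,\Gr b_j\rangle\big|\leq C^ke^{CS(u)}\prod_{i=1}^k\|e^ua_i\|\,\|e^{-u}b_i\|\ .$$
\end{Lem}
\begin{proof}
Let $P_u=e^{-u}Pe^u$ and $\Gr_u=e^{-u}\Gr e^u=(1-P_u)^{-1}$. We must show that the exterior powers satisfy $\|\wedge^k\Gr_u\|\leq C^ke^{CS(u)}$.

Let $P'=\mathbf 1_{G\setminus F}P_u$. Its entries are non-negative and at most those of $e^{c_0}P$, so $\Gr'=(1-P')^{-1}$ has norm at most $C$. With $U=\mathbf 1_FP_u\Gr'$ we have
$$1-P_u=(1-U)(1-P')\ ,\qquad \Gr_u=\Gr'(1-U)^{-1}\ .$$
The operator $U$ is the product of the diagonal operator $\mathbf 1_Fe^{\omega}$ and an operator of norm at most $C$. As $\#F\leq S(u)/c_0$, its singular values $s_i(U)$ satisfy
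$$\prod_i\big(1+s_i(U)\big)\leq\prod_{g\in F}\big(1+Ce^{\omega(g)}\big)\leq e^{CS(u)}\ .$$
The range of $U$ lies in $\ell^2(F)$, so $\det(1-U)$ can be computed on this subspace. Since $(1-U)^{-1}=(1-P')\Gr_u$ and $\mathbf 1_FP'=0$, the matrix of $(1-U)^{-1}$ on $\ell^2(F)$ is $\Gr_u|_{F\times F}$, which is conjugate to $\Gr|_{F\times F}$. Hence
$$|\det(1-U)|^{-1}=\big|\det\Gr|_{F\times F}\big|\leq\|\Gr\|^{\#F}\leq e^{CS(u)}\ .$$
Finally $1-U$ is the orthogonal sum of the identity and of an operator on a finite-dimensional space, which we may take of dimension at least $k$. On this space the product of the $k$ smallest singular values of $1-U$ is $|\det(1-U)|$ divided by the product of the others, and $s_i(1-U)\leq1+s_i(U)$. So
$$\|\wedge^k(1-U)^{-1}\|\leq|\det(1-U)|^{-1}\prod_i\big(1+s_i(U)\big)\leq e^{CS(u)}\ .\qedhere$$
\end{proof}

\subsection{Minors of the kernel $K$}

Two open subsets $A$, $B$ of $X\cup\partial X$ are called \emph{separated} if $d(x,x')>R$ for all $x\in A\cap X$ and $x'\in B\cap X$. We denote by $\partial_GA$ the set of $g\in G$ such that $go\notin A$ and $d(go,x)\leq R$ for some $x\in A\cap X$.

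\begin{Prop}\label{det}
Assume that $h=lv$. There is a constant $C$, independent of the half-space coordinates, with the following property. Let $\xi_1,\dots,\xi_k$, $\eta_1,\dots,\eta_k$ be points of $\Lambda\cap N$ with open neighbourhoods $A_i\ni\xi_i$ and $B_j\ni\eta_j$, such that $A_i$ and $B_j$ are separated for all $i,j$. Then for every weight $u$,
$$\big|\det K(\xi_i,\eta_j)\big|\leq C^ke^{CS(u)}\prod_{i=1}^k\alpha_i\beta_i\ ,$$
where
$$\alpha_i^2=\sum_{g\in\partial_GA_i}p(go,\xi_i)^{2v}e^{2u(g)}\ ,\qquad\beta_j^2=\sum_{g\in\partial_GB_j}p(go,\eta_j)^{2v}e^{-2u(g)}\ .$$
\end{Prop}
\noindent These sums are finite, because $p(go,\xi)=O(e^{-|g|})$ for $go$ outside a neighbourhood of $\xi$.
\begin{proof}
Let $I_i\subset A_i$ and $J_j\subset B_j$ be small balls of $N$ centred at $\xi_i$ and $\eta_j$. For the bilateral walk started at $x_0=g$, put
\begin{align*}
a_i(g)&=\mathbf 1_{go\notin A_i}\ \mathbb P_g\{x_no\in A_i\text{ for all }n<0,\ x_{-\infty}\in I_i\}\ ,\\
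b_j(g)&=\mathbf 1_{go\notin B_j}\ \mathbb P_g\{x_no\in B_j\text{ for all }n>0,\ x_{\infty}\in J_j\}\ .
\end{align*}
A path from $I_i$ to $J_j$ has a first time $T$ outside $A_i$ and a last time $T'$ outside $B_j$, and $T\leq T'$ by separation. Take $T$ as a clock, and sum over $x_T$, $x_{T'}$ and $T'-T$. The Markov property gives
$$\Theta(I_i\times J_j)=\sum_{g,g'}a_i(g)\,\Gr(g,g')\,b_j(g')\ .$$
The function $a_i$ is supported by $\partial_GA_i$. If $I_i$ is small enough, (\ref{density}) and (\ref{steps}) show that on this set
$$a_i(g)\leq g\check\nu(I_i)\leq C\,p(go,\xi_i)^v\,\sigma(I_i)\ .$$
Hence $\|e^ua_i\|\leq C\alpha_i\sigma(I_i)$, and likewise $\|e^{-u}b_j\|\leq C\beta_j\sigma(J_j)$. Apply Lemma \ref{green}, divide by $\prod\sigma(I_i)\sigma(J_i)>0$, and shrink the balls. By Proposition \ref{current}, $\Theta(I_i\times J_j)/\sigma(I_i)\sigma(J_j)$ tends to $cK(\xi_i,\eta_j)$.
\end{proof}

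\section{Weights along a geodesic}\label{small}

\subsection{The Taylor expansion of $K$}

We give degree $1$ to $V$ and degree $2$ to $Z$. This defines a weighted degree for polynomials and for invariant differential operators on $N$. Let $f=\|\cdot\|^{-2v}$ on $N\setminus\{0\}$. Let $\mathcal F_j$ be the space of functions $Df$, where $D$ is a right-invariant operator of weighted degree at most $j$. As $K(\xi,\eta)=f(\xi^{-1}\eta)$, this is the space of functions of $\eta$ spanned by the Taylor coefficients of $K(\cdot,\eta)$ at $0$ of weighted degree at most $j$. For $Z=0$ and $v=Q$, the next lemma is essentially the injectivity lemma of \cite{Bo}.

\begin{Lem}\label{rank}
We have $\dim\mathcal F_j\geq cj^{\,b}$, where $b=\dim N$ if $v>Q/2$, and $b=Q/2$ otherwise.
\end{Lem}
\begin{proof}
Suppose first that $v>Q/2$. By the Poincar\'e--Birkhoff--Witt theorem it suffices to show that $Df=0$ implies $D=0$. Let $\phi_y(\eta)=p((\eta,y),0)^v$. Since $D$ commutes with (\ref{lap}), the function $(\eta,y)\mapsto D\phi_y(\eta)$ is an eigenfunction of the Laplacian, and so is real analytic on $X$. Locally in $\eta\neq0$ and for small $y$ it has a convergent expansion $\sum_{i\geq0}y^{v+2i}f_i(\eta)$, with $f_0=Df=0$. By (\ref{lap}),
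$$2i(2v+2i-Q)f_i+\mathcal L_1f_{i-1}+\mathcal L_2f_{i-2}=0\qquad(i\geq1,\ f_{-1}=0)\ .$$
So all the $f_i$ vanish, and $D\phi_y=0$ for every $y$. But $\phi_1$ is positive and integrable, since $2v>Q$. Therefore $y^{v-Q}\phi_y=y^{-Q}\phi_1\circ\delta_{1/y}$ tends to a positive multiple of the Dirac mass at $0$ as $y\to0$. Thus $D$ annihilates this Dirac mass, and $D=0$.

For the other bound, write $f=q^{-s}$ with $s>0$, where $q=|z|^2$ if $Z=0$ and $q=|z|^4+|t|^2$ otherwise. The case $\dim N=1$ is obvious, and we exclude it. Let $(X_i)$ be the right-invariant vector fields attached to orthonormal bases of $V$ and $Z$, and let $Xq=(X_iq)_i$. If $D$ has ordinary order $m$, and its terms of order $m$ are given by the homogeneous polynomial $D_m$ in the $X_i$, then
$$Df=q^{-s-m}\big(c_mD_m(Xq)+q\cdot\text{polynomial}\big)\ ,\qquad c_m\neq0\ .$$
So $Df=0$ forces $D_m$ to vanish on the image $\mathcal W$ under $Xq$ of the complex zero set of $q$. We claim that the Zariski closure of $\mathcal W$ has dimension at least $Q/2$. Granting this, at least $Q/2$ coordinates are algebraically independent on $\mathcal W$. The ordered monomials in the corresponding $X_i$ then give linearly independent functions $Df$, and the lemma follows.

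If $Z=0$, then $\mathcal W$ is the isotropic cone, of dimension $Q-1\geq Q/2$. Otherwise, extending scalar products bilinearly, we have
$$Xq=\big(4((z\cdot z)z-J_tz),\ 2t\big)\ .$$
Take a complex $t$ with $t\cdot t=-r^2\neq0$. The eigenspaces $V_\pm$ of $J_t$ for the eigenvalues $\pm r$ are isotropic and in duality, and have dimension $\frac12\dim V$. Given $z_-\in V_-\setminus\{0\}$, choose $z_+\in V_+$ with $2z_+\cdot z_-=r$. At the point $(z_++z_-,t)$ we have $q=0$ and $Xq=(8rz_-,2t)$. So the dimension is at least $\frac12\dim V+\dim Z=Q/2$.
\end{proof}

\subsection{Two consequences of the equality $h=lv$}

Let $\psi(x)=\log\varrho(x,0)$, extended continuously to a map $X\cup\partial X\to[-\infty,\infty]$. By (\ref{steps}) there is a constant $C_1$ such that
\begin{equation}\label{psi}
d(x,x')\leq R\ \Longrightarrow\ |\psi(x)-\psi(x')|\leq C_1\frac{y(x)}{\varrho(x,0)}\leq C_1\ .
\end{equation}
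For $\tau>0$ and $L>C_1$ we shall apply Proposition \ref{det} with
\begin{equation}\label{choice}
u=\tau\min\big(\max(\psi,0),L\big)\ ,\qquad A_i=A=\{\psi<0\}\ ,\qquad B_i=B=\{\psi>L\}\ .
\end{equation}
These two sets are separated. We have $u\leq C_1\tau$ on $\partial_GA$ and $u\geq(L-C_1)\tau$ on $\partial_GB$. Moreover $\omega(g)=0$ unless $-C_1\leq\psi(go)\leq L+C_1$.

\begin{Prop}\label{large}
If $h=lv$, then $v\geq\dim X$.
\end{Prop}
\begin{proof}
Suppose that $v<\dim X=\dim N+1$. With $b$ as in Lemma \ref{rank}, we can then fix $w$ such that
$$\max(v,1)<w<b+1\ .$$
Choose a hyperbolic element $\gamma\in G$, and coordinates in which $\gamma(\xi,y)=(\delta_r\kappa\xi,ry)$ with $r>1$. Fix $j\geq1$ and let $k=\dim\mathcal F_j$. We put $L=m\log r$, where the integer $m$ will tend to infinity.

\emph{Lower bound.} The elements of $\mathcal F_j$ are polynomials multiplied by a fixed power of $\|\cdot\|$. By Lemma \ref{zariski}, there are points $\eta_1,\dots,\eta_k\in\Lambda\cap N$ with $\|\eta_i\|>1$ at which the evaluations are independent on $\mathcal F_j$. This means that the Taylor polynomials of weighted degree $j$ of the functions $K(\cdot,\eta_i)$ are independent. So the span of these functions has a basis $\varphi_1,\dots,\varphi_k$ whose lowest homogeneous terms $q_1,\dots,q_k$ are independent and have weighted degrees $j_i\leq j$. By Lemma \ref{zariski} again, there are $\xi_1,\dots,\xi_k\in\Lambda$ with $\|\xi_i\|<1$ and $\det q_{i'}(\xi_i)\neq0$. Along a sequence of $m$ for which $\kappa^m$ tends to the identity, $e^{j_{i'}L}\varphi_{i'}(\gamma^{-m}\xi_i)$ tends to $q_{i'}(\xi_i)$. Hence
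\begin{equation}\label{lower}
\limsup_{m\to\infty}\frac1L\log\big|\det K(\gamma^{-m}\xi_i,\eta_{i'})\big|\geq-kj\ .
\end{equation}

\emph{Upper bound.} Take (\ref{choice}) with $\tau\geq1$. For an integer $s\geq0$, consider the elements $g$ such that $\omega(g)\neq0$ and $e^{-s-1}<y(go)/\varrho(go,0)\leq e^{-s}$. One of $O(L)$ powers of $\gamma$ brings $go$ into $\{0\leq\psi<\log r\}$, and so within distance $s+C$ of $o$. There are thus at most $CLe^{ws}$ such elements. By (\ref{psi}) they satisfy $\omega(g)\leq C_1\tau e^{-s}$. Hence $u$ is a weight, and
$$S(u)\leq CL\sum_{e^s\leq C\tau}\tau e^{(w-1)s}\leq CL\tau^w\ ,$$
with $C$ independent of $j$, $\tau$ and $L$.

Apply Proposition \ref{det} to the points $\xi_i$ and $\gamma^m\eta_i$. As $m\to\infty$ we have $\alpha_i=O(1)$. Since $B=\gamma^m\{\psi>0\}$ and $p(\gamma^mx,\gamma^m\eta)=e^{-L}p(x,\eta)$, we have $\beta_i=O(e^{-(v+\tau)L})$. Finally $K(\gamma^{-m}\xi,\eta)=e^{2vL}K(\xi,\gamma^m\eta)$. So the left side of (\ref{lower}) is at most $C\tau^w-k(\tau-v)$.

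Choosing $\tau=2j+v$, we obtain $kj\leq C(2j+v)^w$ for every $j$. This is impossible, since $k\geq cj^{\,b}$ and $w<b+1$.
\end{proof}

The next proposition is needed only for the quaternionic and octonionic spaces (compare \cite{GT}, \cite{KZ1}).

\begin{Prop}\label{cc}
If $h=lv$, then $G$ is convex cocompact.
\end{Prop}
\begin{proof}
Let $x$ lie on a geodesic with both ends in $\Lambda$, at distance $D$ from the orbit $Go$. We must bound $D$, and may suppose it large. Choose coordinates in which the ends are $0$ and $\infty$ and $x=(0,1)$. Take (\ref{choice}) with $L=3C_1$. The orbit points with $-C_1\leq\psi\leq4C_1$ have height at most $Ce^{-D}$. So by (\ref{psi}), $S(u)=0$ for $\tau=ce^D$ with $c$ small. Apply Proposition \ref{det} with $k=1$, $\xi_1=0$ and $\eta_1\in\Lambda\cap N$ close to $\infty$. By Proposition \ref{large} we have $2v>Q$, so (\ref{steps}) and (\ref{volume}) give $\alpha_1\leq Ce^{C_1\tau}$ and $\beta_1\leq C\|\eta_1\|^{-2v}e^{-2C_1\tau}$. As $K(0,\eta_1)=\|\eta_1\|^{-2v}$, we get $1\leq Ce^{-C_1\tau}$, which bounds $D$.
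\end{proof}

\section{The critical case in complex hyperbolic space}\label{critical}

In this section $X=\mathbb H^n_\C$ with $n\geq2$, and $v=Q=2n$. We show that $h\ne lv$, by testing Proposition \ref{det} on many parallel hyperplanes of the Heisenberg group $N$.

\subsection{A determinant per unit volume}

Write $z=(a+ib,\zeta)$ with $a,b\in\R$ and $\zeta\in\C^{n-2}$, and let $\mathbf e_a\in N$ be the element with $z=(a,0)$ and $t=0$. The subgroup $N_0=\{a=0\}$, with coordinates $(b,\zeta,t)$, is the product of $\R$ and a Heisenberg group (it is $\R^2$ if $n=2$). Every element of $N$ is uniquely $w\mathbf e_a$ with $w\in N_0$. If $w^{-1}w'=(b,\zeta,t)$, then
\begin{equation}\label{kernel}
K(w\mathbf e_a,w'\mathbf e_{a'})=\Big(\big((a'-a)^2+b^2+|\zeta|^2\big)^2+\big(t+2b(a+a')\big)^2\Big)^{-n}\ .
\end{equation}
For $a\neq a'$ this is a bounded integrable function of $w^{-1}w'$.

Let $\tau>0$ be a constant, which will be chosen depending only on $n$. For an integer $W\geq1$ and $\theta\in[\frac14,\frac34]$, let $M$ be the bounded convolution operator on $L^2(N_0)\otimes\C^{W+1}$ with kernel
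$$e^{\tau(a'-a)}K(w\mathbf e_a,w'\mathbf e_{a'})\ ,\qquad a\in\{0,\dots,W\}\ ,\quad a'\in\theta+\{0,\dots,W\}\ .$$
Let $\Omega_T=\{w\in N_0:\|w\|\leq T\}$, and let $M_T$ be the compression of $M$ to $L^2(\Omega_T)\otimes\C^{W+1}$. We shall estimate from below and from above
$$\mathcal D(W,\theta)=\lim_{T\to\infty}\frac1{|\Omega_T|}\log\det(1+M_T^*M_T)\ .$$

We first diagonalize $M$. For $\lambda,\rho>0$ we have
$$\int_\R\frac{e^{-i\lambda t}\,dt}{(\rho^2+t^2)^n}=c_n\int_\lambda^\infty(s^2-\lambda^2)^{n-1}e^{-s\rho}\,ds\ ,$$
with $c_n>0$, as one sees by writing $(\rho\pm it)^{-n}$ as Laplace transforms. So the Fourier transform in $t$ turns (\ref{kernel}) into a mixture of Gaussians, multiplied by $e^{2i\lambda b(a+a')}$. We then take the Fourier transform in $b$, writing the frequency as $4\lambda a_0$ with $a_0\in\R$. In the variable $\zeta$ there remains a twisted convolution with a radial function, which is diagonalized by the Laguerre projections (see \cite{Th}). On the range of the $m$-th projection, $m\geq0$, twisted convolution with $e^{-s|\zeta|^2}$ is the scalar
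$$\Big(\frac{\pi}{s+\lambda}\Big)^{n-2}\Big(\frac{s-\lambda}{s+\lambda}\Big)^m\ .$$
The trace per unit volume of this projection is $(2\lambda/\pi)^{n-2}d_m$, where $d_m$ is the number of monomials of degree $m$ in $n-2$ variables. (For $n=2$, $d_0=1$ and the other $d_m$ vanish.) Thus, at positive frequencies $\lambda$, the operator $M$ decomposes into the matrices
$$\widehat M_{\lambda,a_0,m}=\big(e^{\tau(a'-a)}\widehat K(a,a')\big)_{a,a'}\ ,$$
where, with $c_n'>0$,
\begin{equation}\label{symbol}
\widehat K(a,a')=c_n'\int_\lambda^\infty\frac{(s-\lambda)^{n-1+m}}{(s+\lambda)^{m-1}}\exp\Big(-s(a'-a)^2-\frac{\lambda^2(a+a'-2a_0)^2}s\Big)\frac{ds}{\sqrt s}\ .
\end{equation}
The Plancherel measure is proportional to $d_m\lambda^{n-1}d\lambda\,da_0$. The following is a form of Szeg\H o's limit theorem.

\begin{Lem}\label{szego}
The limit $\mathcal D(W,\theta)$ exists, and for some $c>0$ depending only on $n$,
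$$\mathcal D(W,\theta)\geq c\int_0^\infty\!\!\int_\R\ \sum_{m\geq0}d_m\log\det\big(1+\widehat M_{\lambda,a_0,m}^*\widehat M_{\lambda,a_0,m}\big)\,da_0\,\lambda^{n-1}d\lambda\ .$$
\end{Lem}
\begin{proof}
For $k\geq1$, the trace of $(M_T^*M_T)^k$ is the integral over $\Omega_T^{2k}$ of a cyclic product of left-invariant kernels, each bounded and integrable. For fixed $w$ we have $|\Omega_T\cap\Omega_Tw|/|\Omega_T|\to1$. By dominated convergence, $|\Omega_T|^{-1}\operatorname{Tr}(M_T^*M_T)^k$ tends to the trace of the convolution kernel of $(M^*M)^k$ at the identity. This is the Plancherel integral of $\operatorname{Tr}(\widehat M^*\widehat M)^k$. Approximating $x^{-1}\log(1+x)$ uniformly by polynomials on $[0,\|M\|^2]$, we find that $\mathcal D(W,\theta)$ exists and is the Plancherel integral of $\log\det(1+\widehat M^*\widehat M)$. The negative frequencies $\lambda$ contribute a non-negative amount.
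\end{proof}

\subsection{Lower bound}

In the next two lemmas we put $H=1/\lambda$ and assume that $H\geq20$ and $m\leq H$. Constants depend only on $n$. We write $D=a'-a$ and $E=a+a'-2a_0$, and $q=2n+1$.

\begin{Lem}\label{entire}
The function $D^q\widehat K(a,a')$, defined for $D>0$, extends to an entire function of $(D,E)$. For $D=0$ it equals the constant $c_n'\Gamma(n+\frac12)$. For $|D|,|E|\leq15H$ its modulus is at most $e^{CH}$.
\end{Lem}
\begin{proof}
By (\ref{symbol}),
$$\widehat K=c'_n\int_\lambda^\infty s^{n-\frac12}\,\chi(\lambda/s)\,e^{-sD^2}ds\ ,\qquad\chi(x)=(1-x)^{n-1+m}(1+x)^{1-m}e^{-\lambda E^2x}\ .$$
In the stated range, $|\chi|\leq e^{CH}$ on $[0,1]$ and on the disc $|x|\leq\frac12$. So $\chi=\sum\chi_ix^i$ with $\chi_0=1$ and $|\chi_i|\leq2^ie^{CH}$. The integral over $[\lambda,4\lambda]$ is entire and is bounded by $e^{CH}$. On $[4\lambda,\infty)$ we integrate the series term by term. With $p_i=n+\frac12-i$, the expansion of the incomplete Gamma function gives
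$$\sum_{i\geq0}\chi_i\lambda^i\,\Gamma(p_i)D^{2i-q}\ -\ \sum_{i\geq0}\chi_i\lambda^i(4\lambda)^{p_i}\sum_{k\geq0}\frac{(-4\lambda D^2)^k}{k!\,(p_i+k)}\ .$$
Here $|\Gamma(p_i)|\leq C2^i/i!$ and $|p_i+k|\geq\frac12$. After multiplication by $D^q$, both series converge locally uniformly on $\C^2$, and they are bounded by $e^{CH}e^{4\lambda|D|^2}$ in the stated range. At $D=0$ only the term $i=0$ of the first series remains.
\end{proof}

\begin{Lem}\label{minor}
Let $j=\lfloor H\rfloor$, $a_i=\lfloor a_0\rfloor+i$ for $1\leq i\leq j$, and
$$\Delta(r)=\det\big(\widehat K(a_i,a_k+r)\big)_{1\leq i,k\leq j}\ .$$
There is a constant $C_2$ such that $|\Delta(r)|\geq e^{-C_2H^2}$ for all $r\in[H,2H]$ outside a set of length at most $H/10$.
\end{Lem}
\begin{proof}
By Lemma \ref{entire}, the function $f(r)=\Delta(r)\prod_{i,k}(r+k-i)^q$ extends to an entire function. Expanding the determinant, we get
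$$|f(r)|\leq e^{CH^2}H^{qj(j-1)}\qquad\text{for }|r|\leq11H\ .$$
At $r=0$ only the identity permutation contributes, so
$$|f(0)|=\big(c_n'\Gamma(n+\tfrac12)\big)^j\prod_{i=1}^j\big((i-1)!\,(j-i)!\big)^q\geq e^{-CH^2}H^{qj(j-1)}\ .$$
We use the minimum modulus theorem \cite[Chapter I, Theorem 11]{Le}: if $f$ is holomorphic and $|f|\leq e^A|f(0)|$ on $|r|\leq2e\rho$, with $f(0)\ne0$, then for $0<\epsilon<1$ we have $|f|\geq e^{-C_\epsilon A}|f(0)|$ on $|r|\leq\rho$, outside discs whose radii have sum at most $4\epsilon\rho$. Take $\rho=2H$ and $\epsilon=1/160$. Outside a subset of $[H,2H]$ of length at most $H/10$, we obtain $|f(r)|\geq e^{-CH^2}H^{qj(j-1)}$. To conclude, note that $|\Delta(r)|\geq(3H)^{-qj^2}|f(r)|$ on $[H,2H]$.
\end{proof}

We now fix $\tau=2C_2+2$.

\begin{Prop}\label{below}
For large $W$ we have $\displaystyle\int_{1/4}^{3/4}\mathcal D(W,\theta)\,d\theta\geq c\,W\log W$.
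\end{Prop}
\begin{proof}
Let $20\leq H\leq W/8$, $m\leq H$ and $0\leq a_0\leq W/2$. Each class $\theta+\Z$ meets $[H,2H]$ in at least $H/2$ points. So the set of $\theta\in[\frac14,\frac34]$ for which all these points are exceptional in Lemma \ref{minor} has length at most $1/5$. For any other $\theta$, choose a non-exceptional $r\in(\theta+\Z)\cap[H,2H]$. Then $e^{\tau jr}\Delta(r)$ is a minor of $\widehat M_{\lambda,a_0,m}$, and its modulus is at least $e^{\tau H^2/2-C_2H^2}=e^{H^2}$. Since $\det(1+\widehat M^*\widehat M)$ is the sum of the squared moduli of all minors, and is always at least $1$,
$$\int_{1/4}^{3/4}\log\det\big(1+\widehat M_{\lambda,a_0,m}^*\widehat M_{\lambda,a_0,m}\big)\,d\theta\geq\frac{H^2}2\ .$$
As $\sum_{m\leq H}d_m\geq cH^{n-2}$, Lemma \ref{szego} gives
$$\int_{1/4}^{3/4}\mathcal D(W,\theta)\,d\theta\geq cW\int_{8/W}^{1/20}\lambda^{-(n-2)}\lambda^{-2}\lambda^{n-1}\,d\lambda=cW\log\frac W{160}\ .\qedhere$$
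\end{proof}

\subsection{Upper bound}

\begin{Prop}\label{above}
If $h=lv$, then $\mathcal D(W,\theta)\leq CW$, with $C$ independent of $W$ and $\theta$.
\end{Prop}
\begin{proof}
By Propositions \ref{ac} and \ref{PS}, $\sigma_o$ is the Lebesgue measure, so $\Lambda=\partial X$. The coordinate $a$ is $1$-Lipschitz on $(N,\varrho)$. Let $\Xi=\{w\mathbf e_a:w\in\Omega_T,\ 0\leq a\leq W+1\}$ and
$$u(x)=\tau\max\Big(0,\ \sup_{\eta\in\Xi}\big(a(\eta)-\varrho(x,\eta)\big)\Big)\ .$$
This function is $\tau$-Lipschitz for $\varrho$, equals $\tau a$ on $\Xi$, and vanishes at $\varrho$-distance more than $W+1$ from $\Xi$. By (\ref{steps}), $\omega(g)\leq Cy(go)$. For $g\in F$ the point $go$ thus has height at least $c$, and it lies within $\varrho$-distance $CW$ of $\Xi$. So $u$ is a weight. The $CW$-neighbourhood of $\Xi$ in $N$ is contained in $\{w\mathbf e_a:w\in\Omega_{T+T_0},\ |a|\leq C'W\}$, with $T_0$ independent of $T$. By (\ref{volume}), for $T$ large in terms of $W$,
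$$S(u)\leq CW|\Omega_T|\int_{c}^\infty y^{-Q}\,dy\leq CW|\Omega_T|\ .$$

Let $\xi_i=w_i\mathbf e_{a_i}$ and $\eta_i=w'_i\mathbf e_{a'_i}$, $1\leq i\leq k$, be points indexing rows and columns of $M_T$. They lie in $\Xi$, and $\varrho(\xi_i,\eta_j)\geq\frac14$. Take for $A_i$ and $B_j$ the open $\varrho$-balls of radius $\epsilon$ around them. By (\ref{steps}) these are separated if $\epsilon$ is a small constant. On $\partial_GA_i$ we have $\epsilon\leq\varrho(go,\xi_i)\leq C$, hence $u(g)\leq\tau a_i+C$ and $p(go,\xi_i)\leq Cy(go)$. By (\ref{volume}), $\alpha_i\leq Ce^{\tau a_i}$. In the same way $\beta_j\leq Ce^{-\tau a'_j}$. Proposition \ref{det} now gives
$$\big|\det\big(e^{\tau(a_j'-a_i)}K(\xi_i,\eta_j)\big)\big|\leq C^ke^{CW|\Omega_T|}\ .$$
The squared Hilbert--Schmidt norm of $\wedge^kM_T$ is $(k!)^{-2}$ times the integral of the square of this determinant over all the $\xi_i$ and $\eta_j$. Therefore
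$$\det(1+M_T^*M_T)=\sum_{k\geq0}\|\wedge^kM_T\|_{HS}^2\leq e^{2CW|\Omega_T|}\sum_{k\geq0}\frac{\big(C(W+1)|\Omega_T|\big)^{2k}}{(k!)^2}\leq e^{C'W|\Omega_T|}\ .\qedhere$$
\end{proof}

\section{Main result}\label{main}

We no longer assume that the minimal subspace is the whole space.

\begin{theo}\label{thm}
Let $X$ be a rank one symmetric space of non-compact type. Let $\mu$ be a probability measure whose support is finite and generates, as a group, a non-elementary discrete group $G$ of isometries of $X$.
\begin{enumerate}
\item If $X$ is a real or complex hyperbolic space, then $h<lv$, that is, $\dim\nu<v$.
\item In general the same conclusion holds, except possibly when the minimal subspace $Y$ of $G$ is neither real nor complex hyperbolic, $G$ is convex cocompact, and $v\geq\dim Y$.
\end{enumerate}
\end{theo}
\begin{proof}
By Section \ref{groups} we may replace $X$ by $Y$. In view of (\ref{fund}), suppose that $h=lv$. By Propositions \ref{large} and \ref{cc}, $v\geq\dim Y$ and $G$ is convex cocompact. If $Y$ is real hyperbolic, this contradicts $v\leq Q=\dim Y-1$. If $Y=\mathbb H^n_\C$ with $n\geq2$, then $Q=\dim Y=2n$, so $v=2n$. Propositions \ref{below} and \ref{above} then contradict each other for large $W$.
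\end{proof}

\noindent By Corlette's gap theorem \cite{Co}, a convex cocompact group of isometries of the quaternionic space $\mathbb H^n_{\mathbb H}$, $n\geq2$, or of the octonionic plane is either cocompact or has critical exponent at most $4n$, respectively $16$. So in the exceptional case of the theorem, either $G$ acts cocompactly on $Y$ or $v=\dim Y$.

\begin{Cor}\label{cor}
Whenever $h<lv$, and in particular for all $\mu$ as above in real and complex hyperbolic spaces, $\nu$ is singular with respect to every conformal measure of $G$. In every rank one space, $\nu$ is singular with respect to the Lebesgue measure, except possibly when $G$ is a cocompact lattice of $\mathbb H^n_{\mathbb H}$, $n\geq2$, or of the octonionic plane.
\end{Cor}
\begin{proof}
Let $\sigma'$ be a conformal measure of dimension $s$ with $h<ls$. Let $O(g,r)$ be the set of $\xi$ such that the ray $[o,\xi)$ passes within distance $r$ of $go$. Conformality gives $\sigma'(O(g,r))\leq Ce^{2sr-s|g|}$. For $\epsilon>0$, let $E_n$ be the union of the sets $O(g,\epsilon n)$ over the $g$ such that $\mu^n(g)\geq e^{-n(h+\epsilon)}$ and $|g|\geq n(l-\epsilon)$. Almost surely $x_\infty\in E_n$ for all large $n$. On the other hand
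$$\sigma'(E_n)\leq Ce^{n(h-ls+\epsilon+3s\epsilon)}\ ,$$
which is summable for small $\epsilon$. By the Borel--Cantelli lemma, $\nu$ and $\sigma'$ are mutually singular. Since every conformal measure has dimension at least $v$, this proves the first assertion.

For the second, it remains to consider the case $h=lQ$. Then $v=Q$ and $h=lv$. By Propositions \ref{ac} and \ref{PS}, the Lebesgue measure has support $\Lambda$, so $\Lambda=\partial X$ and $Y=X$. By the theorem, $X$ is quaternionic or octonionic and $G$ is convex cocompact, hence cocompact.
\end{proof}

\noindent We end with a heuristic indication of why the method stops here. The logarithm in Proposition \ref{below} comes from the divergence of $\int d\lambda/\lambda$ at $0$. For a general centre $Z$ the same count suggests the integral $\int\lambda^{\dim Z-2}d\lambda$, which converges at $0$ when $\dim Z$ is $3$ or $7$. The remaining lattices thus seem to require a new idea.

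\begin{thebibliography}{CDKR}

\bibitem[Be]{Be} T. B\'enard, \emph{Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\R)$}, arXiv:2609.17506.

\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, \emph{Central limit theorem on hyperbolic groups}, Izv. Math. 80 (2016).

\bibitem[BHM]{BHM} S. Blach\`ere, P. Ha\"issinsky, P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Bo]{Bo} N. Bogachev, \emph{Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357.

\bibitem[Co]{Co} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem[CDKR]{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi, F. Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. 87 (1991).

\bibitem[Cy]{Cy} J. Cygan, \emph{Subadditivity of homogeneous norms on certain nilpotent Lie groups}, Proc. Amer. Math. Soc. 83 (1981).

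\bibitem[GL]{GL} E. Garc\'ia, P. Lessa, \emph{Dimension drop of harmonic measure for some finite range random walks on Fuchsian Schottky groups}, arXiv:2301.09714.

\bibitem[GT]{GT} I. Gekhtman, G. Tiozzo, \emph{Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[GMM]{GMM} S. Gou\"ezel, F. Math\'eus, F. Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem[GLJ]{GLJ} Y. Guivarc'h, Y. Le Jan, \emph{Sur l'enroulement du flot g\'eod\'esique}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem[K94]{K94} V. Kaimanovich, \emph{Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces}, J. Reine Angew. Math. 455 (1994).

\bibitem[K00]{K00} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).

\bibitem[KLP]{KLP} V. Kaimanovich, V. Le Prince, \emph{Matrix random products with singular harmonic measure}, Geom. Dedicata 150 (2011).

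\bibitem[KV]{KV} V. Kaimanovich, A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[KZ1]{KZ1} D. M. Kim, A. Zimmer, \emph{Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity}, arXiv:2505.16556.

\bibitem[KZ2]{KZ2} D. M. Kim, A. Zimmer, \emph{A note on the singularity conjecture for infinite covolume discrete subgroups}, arXiv:2508.05756.

\bibitem[KT]{KT} P. Kosenko, G. Tiozzo, \emph{Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115.

\bibitem[LP]{LP} V. Le Prince, \emph{Dimensional properties of the harmonic measure for a random walk on a hyperbolic group}, arXiv:math/0411332.

\bibitem[Le]{Le} B. Ya. Levin, \emph{Distribution of zeros of entire functions}, Transl. Math. Monogr. 5, Amer. Math. Soc., 1964.

\bibitem[LNP]{LNP} J. Li, F. Naud, W. Pan, \emph{Kleinian Schottky groups, Patterson--Sullivan measures and Fourier decay}, Duke Math. J. 170 (2021).

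\bibitem[Ro]{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[Su]{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem[T]{T} R. Tanaka, \emph{Dimension of harmonic measures in hyperbolic spaces}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem[Th]{Th} S. Thangavelu, \emph{Harmonic analysis on the Heisenberg group}, Progr. Math. 159, Birkh\"auser, 1998.

\end{thebibliography}

\end{document}
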